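\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\e}{\eqref}
\newcommand{\dep}{\mathsf{d}}
\newcommand{\wt}{\mathsf{w}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Baker--Gammel--Wills conjecture]
{The Baker--Gammel--Wills conjecture for meromorphic functions of hyper-order less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniform convergence of the diagonal Pad\'e approximants to a function $f$ meromorphic in the plane. We prove that some subsequence converges locally uniformly provided $T(r,f)\le \exp(r^{\beta})$ for some $\beta<2$ and some sequence $r\to\infty$. Thus the Baker--Gammel--Wills conjecture is true for a class which includes entire functions of doubly exponential growth. No regularity of the Taylor coefficients is required. The result follows from a criterion stated in terms of best rational approximation. The proof relies on an almost additive law for cross-ratios of the approximants and on a stopping time argument.
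\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $f$ be holomorphic at $z=0$. For every $n\ge0$ there are polynomials $P_n$ and $Q_n\not\equiv0$ of degree at most $n$ such that
\begin{equation}
Q_n(z)f(z)-P_n(z)=O(z^{2n+1}),\qquad z\to0 .
\label{eq:pade}
\end{equation}
The quotient $\pi_n=P_n/Q_n$ is unique and is called the diagonal Pad\'e approximant; see \cite{BGM}.

If $f$ is meromorphic in $\mathbb C$, then $\pi_n\to f$ in measure and in capacity by the theorems of Nuttall \cite{Nut} and Pommerenke \cite{Pom}. Uniform convergence may be destroyed by spurious poles, that is, poles of $\pi_n$ unrelated to those of $f$. Baker, Gammel and Wills \cite{BGW} conjectured in 1961 that such poles can be avoided along a subsequence. In its usual form, their conjecture says that, for $f$ meromorphic in a disc centered at $0$, a subsequence of $\pi_n$ converges to $f$ locally uniformly off the poles of $f$.

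For a disc of finite radius this was disproved by Lubinsky \cite{Lub03} and by Buslaev \cite{Bus}. Their functions are not meromorphic in the plane, and so these examples left the question open for entire and meromorphic functions. We refer to \cite{St, Lub14} for discussions of the various forms of the problem. The positive results in the literature known to us need either a special structure of $f$, such as total positivity \cite{AE}, or an extremely fast approximation. For instance, Lubinsky \cite{Lub85} treated entire functions $\sum c_nz^n$ with $\limsup|c_n|^{1/n^2}<1/3$. All such functions have order zero.

\subsection{Main results}

We denote by $T(r,f)$ the Nevanlinna characteristic.

\begin{theorem}\label{main}
Let $f$ be a transcendental function, meromorphic in $\mathbb C$ and holomorphic at $0$. Suppose that
\begin{equation}
\liminf_{r\to\infty}\frac{\log\log T(r,f)}{\log r}<2 .
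\label{eq:hyper}
\end{equation}
Then a subsequence of $\pi_n$ converges to $f$ in the spherical metric, uniformly on every compact subset of $\mathbb C$.
\end{theorem}

The left-hand side of \e{eq:hyper} is the lower hyper-order of $f$. For an entire function it suffices to have $\max_{|z|=r}|f(z)|\le\exp\exp(r^\beta)$, $\beta<2$, along a sequence of radii. The theorem applies, for example, to $\exp(e^z)$ and to all transcendental solutions of monic linear differential equations whose coefficients are entire of order less than $2$.

We deduce Theorem~\ref{main} from a criterion which is valid in any disc. Put
\[
\rho_n(r)=\inf_{h}\,\sup_{|z|\le r}|f(z)-h(z)|,
\]
where $h$ runs over rational functions of degree at most $n$.

\begin{theorem}\label{crit}
Let $f$ be meromorphic for $|z|<R_0\le\infty$ and holomorphic at $0$. Suppose that, for every $r<R_0$, we have $\rho_n(r)^{1/n}\to0$ and, with some $\sigma=\sigma(r)>0$,
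\begin{equation}
\rho_n(r)^{1/n}\le(\log n)^{-1-\sigma}\quad\text{for infinitely many } n .
\label{eq:fast}
\end{equation}
Then a subsequence of $\pi_n$ converges to $f$ in the spherical metric, uniformly on every compact subset of the disc $|z|<R_0$.
\end{theorem}

The relation $\rho_n^{1/n}\to0$ is Gonchar's condition \cite{Gon73} for convergence in capacity. So a logarithmic rate in this relation is already enough for uniform convergence of a subsequence.

\subsection{Scheme of the approach}

Put $e_u=f-\pi_u$. Our argument has four steps.

A. If $|e_{u+1}|<|e_u|$ on a whole circle centered at $0$, then, by the argument principle, $\pi_{u+1}$ has no more poles inside this circle than $f$. At a given point the error certainly drops for some $u$. The difficulty is to find one $u$ that serves all points of a circle.

B. We localize $u$ by repeated bisection of an interval of indices. The decay of the error across an interval is measured by a cross-ratio of four approximants. The degree of this rational function is controlled by the distance between the indices, however large the indices themselves are. Every bisection spoils some circles, and there are about $\log n$ bisections. So we have to keep the poles of the cross-ratios away from the circles in use.

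C. Suppose that the error decays by a factor $e^{-S}$ per index. We show in Sect.~2.3 that the logarithm of the cross-ratio is then additive under bisection, up to an error of about $e^{-S}$ per index in the norm of $L^1$ over the area. Hence a smoothed count of its poles behaves as an almost nonnegative martingale for nearly $e^{S}$ generations.

D. In Sect.~3 a stopping time argument gives a sequence of bisections along which there are few poles near a suitable annulus. It leads either to the required index or to an interval where the decay is faster by a fixed factor. The second possibility cannot repeat indefinitely. Theorems~\ref{crit} and \ref{main} are then proved in Sect.~4.

The estimates of Sect.~2.2 are versions of the classical lemmas of Cartan and P\'olya, and the selection of intervals is of Calder\'on--Zygmund type. The ideas borrowed in Sect.~4 are indicated there.

\section{Wronskians and cross-ratios}

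\subsection{Preliminaries}

In Sect.~2 and 3 we deal with a rational function $g$ holomorphic at $0$. We suppose that its approximants $\pi_0,\pi_1,\ldots,\pi_M$ are pairwise distinct and that $\pi_M=g$. We put $e_u=g-\pi_u$ and $\pi_{-1}=e_{-1}=\infty$, and we regard all these as functions of $\lambda=1/z$.

Let $p_u(\lambda)=\lambda^uP_u(1/\lambda)$, $q_u(\lambda)=\lambda^uQ_u(1/\lambda)$, $p_{-1}=1$, $q_{-1}=0$. The Wronskians
\[
[u,v]=p_uq_v-p_vq_u,\qquad -1\le u<v\le M,
\]
are nonzero polynomials, and
\begin{equation}
\deg\,[u,v]<v-u .
\label{eq:deg}
\end{equation}
Indeed, for $u\ge0$ the polynomial $P_uQ_v-P_vQ_u$ has degree at most $u+v$ and is $O(z^{2u+1})$ by \e{eq:pade}. For $u=-1$ we have $[u,v]=q_v$.

For $a<i<j<b$, consider the cross-ratio of $\pi_a,\pi_i,\pi_j,\pi_b$:
\begin{equation}
\chi(a,i,j,b)=\frac{[a,i][j,b]}{[a,j][i,b]},\qquad
1-\chi(a,i,j,b)=\frac{[a,b][i,j]}{[a,j][i,b]} .
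\label{eq:chi}
\end{equation}
By the \emph{size} of a rational function of $\lambda$ we mean the total number of its finite zeros and poles. By \e{eq:deg}, the sizes of the functions \e{eq:chi} are at most $2(b-a)$ and $4(b-a)$.

For intervals $U=[u,u']$ and $V=[v,v']$ with $u'<v$, we write $\chi(U,V)=\chi(u,u',v,v')$ and $B(U,V)=1-\chi(U,V)$. The second formula \e{eq:chi} shows that $B(U,V)$ is multiplicative under subdivision of $U$ and of $V$. It also shows that, for $a<a'<u<v<b'<b$,
\begin{equation}
\frac{\chi(a',u,v,b')}{\chi(a,u,v,b)}=B\big([a,a'],[u,v]\big)\,B\big([u,v],[b',b]\big).
\label{eq:axis}
\end{equation}

Let $\nu$ be the normalized area measure on the disc $|\lambda|\le1$, and let $\|\cdot\|$ be the norm of $L^1(\nu)$. We set
\[
\mean{\Phi}=\int\log|\Phi|\,d\nu,\qquad \dep(a,i,j,b)=-\mean{\chi(a,i,j,b)} .
\]
For an interval of indices $I=[t,t+P]$, we put $\chi_I=\chi(t-P,t,t+P,t+2P)$ and $\dep(I)=-\mean{\chi_I}$. For any interval $I$, we denote by $|I|$ its length and by $mI$ the concentric interval of length $m|I|$.

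We fix $\eps\in(0,1/10)$, a power of two $D\ge\max\{2^{20},16/\eps\}$, and
\begin{equation}
\eta=\frac{\eps}{10^4D},\qquad K=\frac{8D}{\eta},\qquad \gamma=\frac{\eta}{40K}.
\label{eq:const}
\end{equation}
The parameter $S$ is always supposed to exceed a sufficiently large number depending only on $\eps$. In Sect.~2 and 3, constants $C$ depend at most on $\eps$.

\subsection{Estimates of rational functions}

\begin{lemma}\label{rat}
Let $\Phi\not\equiv0$ be a rational function of size at most $d$, $d\ge1$, and let $\tau>0$.
\begin{enumerate}[\rm(i)]
\item For $0<\alpha<2$, the set where $\big|\log|\Phi|-\mean\Phi\big|>\tau d$ has $\nu$-measure at most $C_\alpha e^{-\alpha\tau}$.
\item If $\big|\log|\Phi|\big|\le\theta\le1/2$ outside a set of $\nu$-measure at most $\theta$, then $\big\|\log|\Phi|\big\|\le Cd\,\theta\log(1/\theta)$.
\item For $r\in(0,1]$ outside a set of length at most $5e^{-\tau/2}$, we have
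\[
\max_{|\lambda|=r}\log|\Phi(\lambda)|\le\mean\Phi+d(2+\tau).
\]
\item Let $\Delta\subset(0,1]$ be an interval, and let at most $d'$ poles of $\Phi$ have their moduli in $3\Delta$. Then, for $r\in\Delta$ outside a set of length at most $5e^{-\tau/2}$,
\[
\max_{|\lambda|=r}\log|\Phi(\lambda)|\le\mean\Phi+d\big(2+\log|\Delta|^{-1}\big)+d'\tau .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The mean $\mean{\lambda-x}$ equals $\log|x|$ for $|x|\ge1$ and $(|x|^2-1)/2$ for $|x|\le1$. Hence
\begin{equation}
-2-\log^+|\lambda-x|^{-1}\le\log|\lambda-x|-\mean{\lambda-x}\le2,\qquad|\lambda|\le1,\ x\in\mathbb C .
\label{eq:lin}
\end{equation}
The integrals $\int\max\{1,|\lambda-x|^{-\alpha}\}\,d\nu$ are bounded uniformly in $x$. So H\"older's inequality gives $\int\exp\big(\alpha d^{-1}|\log|\Phi|-\mean\Phi|\big)d\nu\le C_\alpha$, whence (i).

Under the assumption of (ii), part (i) implies that $|\mean\Phi|\le Cd$. The integral of $|\log|\Phi||$ over the exceptional set is therefore at most $Cd\theta+d\int_0^\infty\min\{\theta,Ce^{-\tau}\}d\tau$. This proves (ii).

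Finally, $|\lambda-x|\ge|r-|x||$ for $|\lambda|=r$, and $\int_0^1\max\{1,|r-|x||^{-1/2}\}dr\le5$. By H\"older's inequality again, the sum of $\log^+|r-|x||^{-1}$ over any $m$ points $x$ is at most $m\tau$ outside a set of length $5e^{-\tau/2}$. Together with \e{eq:lin}, this yields (iii). For (iv), we use this bound only for the poles with moduli in $3\Delta$. The other poles are at distance at least $|\Delta|$ from the circle.
\end{proof}

\subsection{Chains}

An interval of indices $J$ is called \emph{deep} if
\[
\dep(J)\ge(1-\eps)S|J| .
\]
Consider indices $t_u=t_0+up$, $0\le u\le m$, where $3\le m\le7D$. The intervals $[t_u,t_{u+1}]$ are called cells. We say that these indices form a \emph{chain with step $p$} if all cells, except possibly the first and the last, are deep.

\begin{lemma}\label{chain}
For any points $a<i<j<b$ of a chain with step $p$,
\begin{equation}
\Big\|\log|\chi(a,i,j,b)|-\sum_{J\subset[i,j]}\log|\chi_J|\Big\|\le p\,e^{-S/30},
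\label{eq:chain}
\end{equation}
where the sum is taken over cells. In particular,
\begin{equation}
\dep(a,i,j,b)\ge(1-\eps)S(j-i)-p .
\label{eq:chain1}
\end{equation}
\end{lemma}

\begin{proof}
Each $\chi_J$ has size at most $6p$. By Lemma~\ref{rat}(i), outside a set of measure $Ce^{-S/24}$ we have $|\chi_J|\le\theta:=e^{-S/4}$ for all inner cells. Fix such a point $\lambda$ at which no Wronskian vanishes. Apply to the values $\pi_{t_u}(\lambda)$ a M\"obius map sending $\pi_{t_0}(\lambda)$ to $\infty$, and denote the images by $x_u$. Put $d_u=x_{u+1}-x_u$, $\xi_u=d_{u+1}/d_u$ for $u\ge1$, and $\xi_0=0$. Then
\[
\chi_{[t_u,t_{u+1}]}=\frac{\xi_u}{(1+\xi_{u-1})(1+\xi_u)},\qquad1\le u\le m-2 .
\]
By induction, $|\xi_u|\le2\theta$ and $\xi_u=\chi_{[t_u,t_{u+1}]}(1+O(\theta))$. It follows that $x_v-x_u=d_u(1+O(\theta))$ for $1\le u<v$. If $i=t_u$ and $j=t_v$, we thus obtain
\[
\chi(a,i,j,b)=\frac{d_v}{d_u}\,(1+O(\theta))=(1+O(D\theta))\prod_{J\subset[i,j]}\chi_J .
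\]
The quotient $\chi(a,i,j,b)/\prod\chi_J$ has size at most $56Dp$. So Lemma~\ref{rat}(ii) bounds the left-hand side of \e{eq:chain} by $CpSe^{-S/24}$.
\end{proof}

When the four points are many cells apart, the error is much smaller. This is our key estimate.

\begin{lemma}\label{add}
Let $I$ be an interval of length $P=Dp$ with halves $I'$, $I''$. Suppose that the division of $3I$ into cells of length $p$ is a chain. Then
\begin{equation}
\big\|\log|\chi_I|-\log|\chi_{I'}|-\log|\chi_{I''}|\big\|\le P\,e^{-(1-3\eps)S}.
\label{eq:add}
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[t,t+P]$, $a=t-P$, $b=t+2P$. By \e{eq:chi},
\[
\chi_I=\chi(a,t,t+P/2,b)\,\chi(a,t+P/2,t+P,b).
\]
We apply \e{eq:axis} to both factors and use the multiplicativity of $B$. This represents $\chi_{I'}\chi_{I''}/\chi_I$ as a product of at most $4D^2$ factors $1-\chi(U,V)$, where $U$ and $V$ are cells at a distance $d\ge Dp/2$ from each other.

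The function $\chi(U,V)$ has size at most $2d+4p$, and its mean is at most $-(1-\eps)Sd+p$ by \e{eq:chain1}. Where $|\chi(U,V)|>e^{-S}$, its logarithm therefore exceeds the mean by more than $\tau(2d+4p)$ with
\[
\tau=S\,\frac{(1-\eps)d-2p}{2d+4p}\ge\frac S2\Big(1-\eps-\frac8D\Big).
\]
By Lemma~\ref{rat}(i) with $\alpha=2-\eps$, this happens on a set of measure at most $Ce^{-(1-2\eps)S}$. Elsewhere $|\log|1-\chi(U,V)||\le2e^{-S}$. Since $1-\chi(U,V)$ has size at most $12P$, Lemma~\ref{rat}(ii) gives
\[
\big\|\log|1-\chi(U,V)|\big\|\le CPSe^{-(1-2\eps)S}.
\]
Summation over $U$ and $V$ yields \e{eq:add}.
\end{proof}

\subsection{Counting zeros}

Let $\varphi$ be a smooth function with compact support in the open unit disc such that
\begin{equation}
0\le\varphi\le1,\qquad|\nabla^2\varphi|\le e^{5\sqrt S},
\label{eq:phi}
\end{equation}
where $\nabla^2$ is the Laplacian. Let $Z(u,v)$ be the sum of the values of $\varphi$ at the zeros of the Wronskian $[u,v]$, so that $0\le Z(u,v)\le v-u$. Define the weight
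\begin{equation}
\begin{split}
\wt(a,i,j,b)&=Z(a,j)+Z(i,b)-Z(a,i)-Z(j,b)\\
&=-\frac12\int\log|\chi(a,i,j,b)|\,\nabla^2\varphi\,d\nu .
\end{split}
\label{eq:wt}
\end{equation}
We write $\wt(I)$ for the weight corresponding to $\chi_I$. An interval $I$ is called \emph{light} if $\wt(I)\le D^{-1/2}|I|$.

\begin{lemma}\label{zeros}
Consider a chain with step $p$.
\begin{enumerate}[\rm(i)]
\item If the endpoints of $I$ and of $3I$ belong to the chain, then $\wt(I)\ge-4p$.
\item Let $|I|=P=Dp$, and let the chain fill $7I$. If the five intervals of length $P$ forming $5I$ are light, then $Z(u,v)\le6D^{-1/2}P$ for all points $u<v$ of the chain lying in $5I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W(u,v)=\sum_{J\subset[u,v]}\wt(J)$, the sum being taken over cells. By \e{eq:chain}, \e{eq:phi} and \e{eq:wt}, we have $|\wt(a,u,v,b)-W(u,v)|\le p/10$ for points $a<u<v<b$ of the chain. Taking $a=u-p$ and $b=v+p$, we see that
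\begin{equation}
0\le Z(u-p,v)\le W(u,v)+3p
\label{eq:ZW}
\end{equation}
for all inner points $u<v$. In particular, $W(u,v)\ge-3p$, which gives (i).

In case (ii), the sum $W$ over the whole of $5I$ is at most $5D^{-1/2}P+p$. By additivity and the lower bound just obtained, the sum $W$ over any subinterval is at most $5D^{-1/2}P+7p$. Now \e{eq:ZW} yields $Z(u,v)\le5D^{-1/2}P+10p$ if $v-u\ge2p$. For $v-u=p$ this bound is trivial. It remains to note that $10p\le D^{-1/2}P$.
\end{proof}

\section{A circle on which the error drops}

We exclude from consideration the finitely many radii $r$ for which some Wronskian has a zero on the circle $|\lambda|=r$. This section is devoted to the following result.

\begin{theorem}\label{finite}
Let $\sigma>0$, and let $\Delta_0\subset[1/4,1/2]$ be an interval of positive length. Let $n$ be sufficiently large, depending only on $\sigma$ and $\Delta_0$. Suppose that $g$ is as in Sect.~{\rm 2.1}, that $0\le n_0<n<M\le3n$, and that
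\begin{equation}
\mean{e_n/e_{n_0}}\le-(1+\sigma)\,n\log\log n .
\label{eq:hyp}
\end{equation}
Then there exist $u$, $n_0\le u<n$, and $r\in\Delta_0$ such that
\begin{equation}
|e_{u+1}(\lambda)|\le|e_u(\lambda)|/10\quad\text{for all }|\lambda|=r .
\label{eq:win}
\end{equation}
\end{theorem}

We argue by contradiction. \emph{Throughout this section we assume that no such $u$ and $r$ exist.}

\subsection{Frames}

Indices $a<i<j<b$ with $n_0\le i<j\le n$ and $\dep(a,i,j,b)>0$ are said to form a \emph{frame on a set} $E\subset\Delta_0$ if
\[
|e_i|\le|e_a|/10,\quad|e_j|\le|e_i|/10,\quad|e_b|\le|e_j|/10\qquad\text{whenever }|\lambda|\in E .
\]
Given a frame, we put $k=b-a$ and define the levels
\[
\ell(u)=\mean{[u,b]/[a,u]},\qquad i\le u\le j .
\]
Then $\dep(a,u,v,b)=\ell(u)-\ell(v)$ for $u<v$. Let $\ell^*(u)$ be the point of the segment $[\ell(j),\ell(i)]$ nearest to $\ell(u)$. The \emph{drop} across an interval $J=[u,v]$ is
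\[
x(J)=x(u,v)=\ell^*(u)-\ell^*(v).
\]
It is additive, and $x(i,j)=\dep(a,i,j,b)$. We also use the functions
\begin{equation}
Y_u=\frac{e_u-e_b}{1-e_u/e_a},\qquad\text{for which}\quad
\frac{Y_v}{Y_u}=\frac{[a,u][v,b]}{[a,v][u,b]} .
\label{eq:Y}
\end{equation}
The last quotient has size at most $2k$ and mean $\ell(v)-\ell(u)$. Put $\omega=e^{-\gamma S/5}$.

\begin{lemma}\label{desc}
Consider a frame on $E$, and let $i\le u<v\le j$, $x(u,v)>0$.
\begin{enumerate}[\rm(i)]
\item The quotients $Y_{v'}/Y_{u'}$, where $u'\in\{u,i\}$ and $v'\in\{v,j\}$, have means at most $-x(u,v)$. If $|\lambda|\in E$ and their moduli at $\lambda$ are at most $1/20$, then $|e_v(\lambda)|\le|e_u(\lambda)|/10$.
\item If $x(u,v)\ge\gamma Sk$, then $|e_v|\le|e_u|/10$ on the circles $|\lambda|=r$ for all $r\in E$ outside a set of length at most $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x(u,v)>0$, we have $\ell^*(u)=\min\{\ell(u),\ell(i)\}$ and $\ell^*(v)=\max\{\ell(v),\ell(j)\}$. This gives the bound on the means.

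The definition of a frame implies that $|Y_i|\le|e_a|/8$ and $|e_b|\le|Y_j|/8$. Put $y_+=\min\{|Y_u|,|Y_i|\}$ and $y_-=\max\{|Y_v|,|Y_j|\}$, so that $y_-\le y_+/20$. Inverting \e{eq:Y}, we get $e_w=(Y_w+e_b)/(1+Y_w/e_a)$. Therefore
\[
|e_v|\le\frac97\,y_-,\qquad|e_u|\ge\frac{|Y_u|-|e_b|}{1+|Y_u|/|e_a|}\ge\frac79\,y_+,
\]
because the middle fraction increases with $|Y_u|$. This proves (i).

For (ii), we apply Lemma~\ref{rat}(iii) to the four quotients with $d=2k$ and $\tau=\gamma S/2-4$. The exceptional set has length at most $20e^{2-\gamma S/4}\le\omega$.
\end{proof}

By part (ii) and our standing assumption, every frame on a set $E$ of length $|E|>\omega$ satisfies
\begin{equation}
x(u,u+1)<\gamma Sk,\qquad i\le u<j .
\label{eq:nojump}
\end{equation}

\begin{lemma}\label{comp}
There is an absolute constant $C_0$ with the following property. If $i\le u_1<u_2<u_3<u_4\le j$ and $\ell(u_m)-\ell(u_{m+1})\ge C_0k$ for $m=1,2,3$, then
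\[
\big|\dep(u_1,u_2,u_3,u_4)-\ell(u_2)+\ell(u_3)\big|\le C_0k .
\]
\end{lemma}

\begin{proof}
Put $y_m=Y_{u_{m+1}}/Y_{u_m}$. The M\"obius invariance of the cross-ratio gives
\[
\chi(u_1,u_2,u_3,u_4)=y_2\,\frac{(1-y_1)(1-y_3)}{(1-y_1y_2)(1-y_2y_3)} .
\]
By Lemma~\ref{rat}(i), there is a point $\lambda$ at which the logarithms of $|y_1|$, $|y_2|$, $|y_3|$ and $|\chi|$ all differ from their means by $O(k)$. If $C_0$ is large, then $|y_m(\lambda)|\le1/10$. It remains to evaluate the identity above at this point.
\end{proof}

\subsection{Steep intervals}

An interval $[u,v]\subset[i,j]$ is called \emph{steep} for a given frame if, for some $p$,
\[
v-u\le p,\qquad p\ge k/K,\qquad x(u,v)\ge(1+\eta)Sp .
\]
We put $S'=(1+\eta/2)S$.

\begin{lemma}\label{steep}
Suppose that a frame on $E$, $|E|>\omega$, has a steep interval. Then there is a frame $(a',i',j',b')$ on a set $E'\subset E$ such that $|E\setminus E'|\le3\omega$ and $\dep(a',i',j',b')\ge S'(b'-a')$.
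\end{lemma}

\begin{proof}
Put $h=x(u,v)$ and $\theta=\eta/40$, so that $\theta h\ge\gamma Sk$. By \e{eq:nojump}, $\ell^*$ decreases by less than $\theta h$ at each step. Let $a',i',j',b'$ be the first indices $w>u$ at which $x(u,w)$ is at least
\[
\theta h,\qquad3\theta h,\qquad(1-4\theta)h,\qquad(1-2\theta)h,
\]
respectively. Each of these values is exceeded by less than $\theta h$. Thus $u<a'<i'<j'<b'\le v$, we have $\ell=\ell^*$ at these four indices, and
\[
x(a',i')\ge\theta h,\qquad x(i',j')\ge(1-8\theta)h,\qquad x(j',b')\ge\theta h .
\]
By Lemma~\ref{comp},
\[
\dep(a',i',j',b')\ge(1-\eta/5)(1+\eta)Sp-C_0Kp\ge S'p\ge S'(b'-a').
\]
Lemma~\ref{desc}(ii), applied three times, provides the set $E'$.
\end{proof}

\subsection{The stopping time argument}

An \emph{$S$-configuration} consists of an interval $\Delta\subset\Delta_0$ and a frame $(a,i,j,b)$ on a set $E\subset\Delta$ such that
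\begin{equation}
\dep(a,i,j,b)\ge S(b-a),\qquad|\Delta|\ge e^{-\sqrt S},\qquad|E|\ge\big(\tfrac12+S^{-1/2}\big)|\Delta| .
\label{eq:conf}
\end{equation}

\begin{proposition}\label{step}
Suppose that
\begin{equation}
\log_2(M+1)\le e^{(1-4\eps)S}.
\label{eq:gen}
\end{equation}
If an $S$-configuration exists, then an $S'$-configuration exists.
\end{proposition}

\begin{proof}
If the given frame has a steep interval, the assertion follows from Lemma~\ref{steep}, with the same $\Delta$. So we suppose that it has none. Some step has a drop of at least $S$, and hence \e{eq:nojump} implies that $k=b-a>1/\gamma>K$. Choose a power of two $p_0$ with $k/K\le p_0<2k/K$, and put $P_0=Dp_0$. Then $P_0<\eta k/4$.

Below, a dyadic interval is an interval $[mP,(m+1)P]$, where $m\in\mathbb Z$ and $P\ge D$ is a power of two. Its cells are its $D$ equal parts. Its \emph{defect} is
\[
\delta(I)=(1+2\eta)S|I|-\dep(I).
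\]

\emph{Step 1: the initial intervals.} Divide $[i,j]$ by the multiples of $p_0$. There are at most $(j-i)/p_0+2$ pieces $J$. Each has $x(J)<(1+\eta)Sp_0$, and the drops add up to at least $Sk$. Therefore $j-i\ge(1-2\eta)k$ and
\begin{equation}
\sum_J\big((1+\eta)Sp_0-x(J)\big)\le2\eta Sk .
\label{eq:sum0}
\end{equation}
Call $J$ poor if $x(J)<(1-\eps/2)Sp_0$. By \e{eq:sum0}, there are at most $4\eta k/(\eps p_0)$ poor pieces. Let $\mathcal G$ be the family of dyadic intervals $I$ of length $P_0$ such that $5I$ lies in $[i,j]$ and contains no poor piece. By \e{eq:const},
\begin{equation}
\sum_{I\in\mathcal G}|I|\ge(1-2\eta)k-6P_0-20\eta Dk/\eps\ge0.99\,k .
\label{eq:G}
\end{equation}

Let $I\in\mathcal G$. The function $\ell^*$ strictly decreases along the multiples of $p_0$ in $5I$, so $\ell^*=\ell$ at those which are interior to $5I$. By Lemma~\ref{comp}, $|\dep(J)-x(J)|\le C_0k\le\eta Sp_0$ for all pieces $J\subset3I$ and also for $J=I$. Hence all pieces in $3I$ are deep. Moreover, by \e{eq:sum0},
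\begin{equation}
\delta(I)\ge0\quad(I\in\mathcal G),\qquad\sum_{I\in\mathcal G}\delta(I)\le4\eta Sk .
\label{eq:def0}
\end{equation}

\emph{Step 2: the annulus.} Divide $\Delta$ into $\lceil S\rceil$ equal intervals $\Delta'$. Then $|\Delta'|\ge e^{-\sqrt{S'}}$. For each of them choose a radial function $\varphi$ satisfying \e{eq:phi}, equal to $1$ for $|\lambda|\in3\Delta'$ and vanishing unless $|\lambda|$ is interior to $5\Delta'$. The sum of these functions is at most $5$. The denominators in \e{eq:chi} of all $\chi_I$, $I\in\mathcal G$, have at most $4k$ zeros in total. So the inequality
\begin{equation}
\sum_{I\in\mathcal G}\wt(I)\le k/D
\label{eq:wt0}
\end{equation}
fails for at most $20D$ of the intervals $\Delta'$. Among the others we can fix one for which
\begin{equation}
|E\cap\Delta'|\ge\big(\tfrac12+S^{-1/2}-20D/S\big)|\Delta'| .
\label{eq:dens}
\end{equation}
From now on, weights refer to the corresponding function $\varphi$.

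\emph{Step 3: the selection.} The \emph{candidates} of generation zero are the intervals of $\mathcal G$. A candidate is \emph{good} if it is light and all its cells are deep; otherwise it is \emph{rejected}. A candidate $I$ is \emph{active} if the seven dyadic intervals of length $|I|$ forming $7I$ are all good candidates. The candidates of the next generation are the halves of the active intervals of length greater than $D$.

Let $I=[t,t+P]$ be active and $p=P/D$. The cells of length $p$ in $7I$ form a chain. We claim that
\[
F(I)=(t-2P,\ t-P,\ t+2P,\ t+3P)
\]
is a frame on a set $E_I\subset E\cap\Delta'$ such that
\begin{equation}
|(E\cap\Delta')\setminus E_I|\le3\omega+e^{-S}.
\label{eq:EI}
\end{equation}
The number $\dep(F(I))$ is positive by \e{eq:chain1}. For $I\in\mathcal G$, the three inequalities defining a frame follow from Lemma~\ref{desc}(ii) applied to the original frame, at the cost of a set of length $3\omega$. There are at most $e^S$ generations by \e{eq:gen}. So it suffices to show that the passage from $I$ to an active half $I'$ costs at most $e^{-2S}$.

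We work in the frame $F(I)$. By \e{eq:chain1}, its levels decrease along the points of the chain in $3I$, so that $\ell^*=\ell$ at these points. The points of $F(I')$ are among them, and the drop between two consecutive points of $F(I')$ is at least $SP/3$. Thus, by Lemma~\ref{desc}(i), we have to bound twelve quotients \e{eq:Y} of size at most $10P$ and mean at most $-SP/3$. By Lemma~\ref{zeros}(ii), each has at most $12D^{-1/2}P$ poles with moduli in $3\Delta'$. Lemma~\ref{rat}(iv) with $\tau=5S$ bounds the logarithms of their moduli by
\[
-SP/3+10P\big(2+\sqrt{S'}\big)+60D^{-1/2}SP\le-\log20
\]
outside a set of radii of length $60e^{-5S/2}\le e^{-2S}$. This proves the claim.

Suppose that $F(I)$ has a steep interval for some active $I$. Then Lemma~\ref{steep} gives a frame with $\dep\ge S'(b'-a')$ on a set $E'\subset\Delta'$. By \e{eq:dens} and \e{eq:EI},
\[
|E'|/|\Delta'|\ge\tfrac12+S^{-1/2}-(20D+1)/S\ge\tfrac12+(S')^{-1/2},
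\]
and we have an $S'$-configuration. It remains to obtain a contradiction when no frame $F(I)$ has a steep interval. Note that no active interval has length $D$. Indeed, its cells would be single steps with drops at least $S/2$, contrary to \e{eq:nojump} for $F(I)$. Thus every active interval is bisected.

\emph{Step 4: lower bounds for defects and weights.} We show that every candidate $I'$ satisfies
\begin{equation}
\delta(I')\ge0,\qquad\wt(I')\ge-8|I'|/D,
\label{eq:low}
\end{equation}
and that
\begin{equation}
\delta(I')\ge\eps S|I'|/D\quad\text{if some cell of $I'$ is not deep}.
\label{eq:low1}
\end{equation}
For $I'\in\mathcal G$, this follows from Step~1 and Lemma~\ref{zeros}(i). Let $I'$ be a half of an active interval $I$ of length $P=Dp$. The bound for $\wt(I')$ is Lemma~\ref{zeros}(i) for the chain in $7I$.

Consider drops in the frame $F(I)$. A cell of length $p$ in $3I$ has a drop of at least $(1-\eps)Sp-p$ by \e{eq:chain1}. Each of its halves has a drop of less than $(1+\eta)Sp/2$, since it is not steep. Hence each half has a drop of at least $Sp/4$, and $\ell^*=\ell$ at the midpoint as well. By Lemma~\ref{comp},
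\[
|\dep(J)-x(J)|\le5C_0P\le\eta Sp/2
\]
for every cell $J$ of $I'$ and also for $J=I'$. Consequently,
\[
\delta(I')\ge\sum_J\big((1+\eta)S|J|-x(J)\big),
\]
where $J$ runs over the cells of $I'$. All terms are positive, and the term of a cell which is not deep is at least $\eps S|J|$. This proves \e{eq:low} and \e{eq:low1}.

\emph{Step 5: the count.} Let $\mathcal L$ be the family of candidates that are not active. They form a partition of the union of $\mathcal G$. By \e{eq:gen}, the total length of all active intervals is at most $ke^{(1-4\eps)S}$. We apply Lemma~\ref{add} to each of them and use \e{eq:phi} and \e{eq:wt}. It follows that the sums of $\delta(I)$ over $\mathcal L$ and over $\mathcal G$ differ by at most $ke^{-\eps S+5\sqrt S}$, and the same is true for $\wt(I)$. So \e{eq:def0} and \e{eq:wt0} give
\[
\sum_{I\in\mathcal L}\delta(I)\le5\eta Sk,\qquad
\sum_{I\in\mathcal L}\big(\wt(I)+8|I|/D\big)\le10k/D .
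\]
All terms are nonnegative by \e{eq:low}. In view of \e{eq:low1}, the candidates having a cell that is not deep have total length at most $5\eta Dk/\eps=k/2000$. The candidates that are not light have total length at most $10D^{-1/2}k\le k/100$.

Let us also call rejected the dyadic intervals of length $P_0$ that meet $[a-3P_0,b+3P_0]$ and do not belong to $\mathcal G$. By \e{eq:G}, their total length is at most $0.02\,k$. Thus all rejected intervals together have length at most $0.04\,k$.

We claim that every good $I\in\mathcal L$ lies in the closed $(6|I^*|-3|I|)$-neighborhood of some rejected interval $I^*$ with $|I^*|\ge|I|$. We use induction on the generation. Since $I$ is not active, it lies in the $3|I|$-neighborhood of a dyadic interval $I_1$ of the same length which is not a good candidate. If $I_1$ is contained in a rejected interval, the claim is clear. Otherwise $I_1$ is contained in a good interval $I_2\in\mathcal L$ with $|I_2|\ge2|I|$. We then take the interval $I^*$ provided by the claim for $I_2$, and note that $6|I^*|-3|I_2|+3|I|\le6|I^*|-3|I|$.

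It follows that the intervals $13I^*$, with $I^*$ rejected, cover the union of $\mathcal G$. Their total length is at most $0.52\,k$, which contradicts \e{eq:G}.
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}

Choose $\eps$ so small that $(1-4\eps)(1+\sigma)>1+\eps$, and put
\[
S=(1+\eta)^{-1}(1+\sigma)\log\log n .
\]
If $n$ is large, then $S$ is large, \e{eq:gen} holds, and $|\Delta_0|\ge e^{-\sqrt S}$.

Consider the indices $(-1,n_0,n,M)$. We have $e_{-1}=\infty$, $e_M=0$ and $\chi(-1,n_0,n,M)=e_n/e_{n_0}$. This function has size at most $8n$. By \e{eq:hyp} and Lemma~\ref{rat}(iii) with $\tau=S/10$, these indices form a frame on $\Delta_0$ with a set of length $5e^{-S/20}$ removed. The interval $[n_0,n]$ is steep for this frame, with $p=n$. So Lemma~\ref{steep} gives an $S$-configuration.

Condition \e{eq:gen} persists when $S$ increases. By Proposition~\ref{step}, $S$-configurations therefore exist for arbitrarily large $S$. This contradicts the first inequality \e{eq:conf}, since there are only finitely many quadruples of indices. \qed

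\section{Pad\'e approximants}

\subsection{Proof of Theorem~\ref{crit}}

We may suppose that $f$ is not rational. By the diagonal process, it suffices to find a convergent subsequence in each disc $|z|\le r_0<R_0$. Dilations of $z$ commute with Pad\'e approximation. So we may assume that, for some $\theta\in(0,1/2)$,
\[
r_0\le2-\theta,\qquad r_1:=2+2\theta<R_0,
\]
and that $f$ has no poles in the annulus $2-\theta\le|z|\le2+\theta$. Let $N$ be the number of poles of $f$ in $|z|<2$, counted with multiplicities. In this subsection, constants $C$ do not depend on $n$.

We start with the standard comparison of $\pi_n$ with a best approximant; cf.\ \cite{Pom, Gon73}. Let $h=P/Q$ be an irreducible fraction of degree at most $n$ such that $|f-h|\le\epsilon_n$ for $|z|\le r_1$. The poles of $h$ and $f$ in this disc coincide, together with their multiplicities. Let $\Theta$ be the Taylor polynomial of degree $2n$ of $f-h$, and put $g=h+\Theta$. Then $g-f=O(z^{2n+1})$, so that $g$ and $f$ have the same approximants $\pi_0,\ldots,\pi_n$. By Cauchy's inequalities,
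\begin{equation}
|\Theta|\le(2n+1)\epsilon_n,\qquad|g-f|\le(2n+2)\epsilon_n,\qquad|z|\le r_1 .
\label{eq:gf}
\end{equation}
The polynomial
\[
Q(Q_ng-P_n)=QQ_n\Theta+(Q_nP-P_nQ)
\]
is $O(z^{2n+1})$, and the last bracket has degree at most $2n$. So this polynomial consists of the terms of $QQ_n\Theta$ of degree greater than $2n$. Hence
\begin{equation}
|g(z)-\pi_n(z)|\le2n(2n+1)\,\epsilon_n\,\frac{\max_{|\zeta|=r_1}|Q(\zeta)Q_n(\zeta)|}{|Q(z)Q_n(z)|},\qquad|z|\le r_1 .
\label{eq:NP}
\end{equation}
We apply \e{eq:lin} and Lemma~\ref{rat}(i),(iii) to the polynomial $\lambda^{2n}(QQ_n)(1/\lambda)$ and to its reciprocal. They show that the fraction in \e{eq:NP} is at most $C^n$ in two situations:
\begin{enumerate}[\rm(a)]
\item in the annulus $1/2\le|\lambda|\le1$, outside a set of $\nu$-measure $1/10$;
\item on some circle $|z|=r_n'$ with $2-\theta<r_n'<2$.
\end{enumerate}

\begin{lemma}\label{poles}
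For infinitely many $m$, the approximant $\pi_m$ has at most $N$ poles in the disc $|z|<2$.
\end{lemma}

\begin{proof}
Fix $n_0$. We find such an index $m>n_0$. Take a large $n$ for which \e{eq:fast} holds with $r=r_1$, and put $\epsilon_n=2(\log n)^{-(1+\sigma)n}$. The annulus in (a) has $\nu$-measure $3/4$. Since $f\ne\pi_{n_0}$, the function $|f-\pi_{n_0}|$ is bounded below there by a positive constant outside a set of measure $1/10$. So \e{eq:gf}, \e{eq:NP} and (a) give
\begin{equation}
|g-\pi_n|<C^n\epsilon_n\,|g-\pi_{n_0}|
\label{eq:ratio}
\end{equation}
on a set of $\nu$-measure greater than $1/2$.

Write $g=\Pi/Q$, where $\deg\Pi\le M:=3n$, and let $c_l$ be the Taylor coefficients of $g$. For $1\le m\le M$, the determinant $\det(c_{i+j+1})_{0\le i,j<m}$ is a polynomial in the coefficients of $\Pi$. It is not identically zero, as the choice $\Pi=z^m$ shows. So we can choose polynomials $\Pi_s\to\Pi$ of degree at most $M$ for which none of these determinants vanishes. The $m$-th approximant of $g_s=\Pi_s/Q$ then has degree exactly $m$ for $m\le M$, and the $M$-th approximant is $g_s$. Thus $g_s$ satisfies the assumptions of Sect.~2.1.

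We normalize the Pad\'e denominators of $g_s$ to have unit norm and pass to a subsequence along which they converge. The limits are Pad\'e denominators of $g$, and the approximants converge outside finite sets. Therefore, for large $s$, inequality \e{eq:ratio} holds for $g_s$ and its approximants on a set of measure at least $1/2$. By Lemma~\ref{rat}(i), the errors $e_u$ of $g_s$ satisfy
\[
\mean{e_n/e_{n_0}}\le\log\epsilon_n+Cn\le-(1+\sigma/2)\,n\log\log n .
\]

Theorem~\ref{finite} with $\Delta_0=[(2+\theta)^{-1},1/2]$ now gives an index $u\in[n_0,n)$ and a circle in the annulus $2\le|z|\le2+\theta$ on which \e{eq:win} holds. Let $P_u,Q_u,P_{u+1},Q_{u+1}$ refer to $g_s$. By \e{eq:pade},
\[
e_u=\frac{z^{2u+1}H(z)}{Q(z)Q_u(z)},\qquad e_u-e_{u+1}=\frac{c\,z^{2u+1}}{Q_u(z)Q_{u+1}(z)},
\]
where $H$ is a polynomial and $c\ne0$. By \e{eq:win}, the function
\[
\frac{HQ_{u+1}}{cQ}=\Big(1-\frac{e_{u+1}}{e_u}\Big)^{-1}
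\]
has winding number zero along the circle. The polynomial $Q$ has $N$ zeros inside it. Hence $Q_{u+1}$ has at most $N$ zeros in $|z|<2$.

Finally, we let $s\to\infty$ along a subsequence on which $u$ is constant. By Hurwitz's theorem, the approximant $\pi_{u+1}$ of $g$ has at most $N$ poles in $|z|<2$. Since $u+1\le n$, it is also the approximant of $f$.
\end{proof}

We conclude by the argument of Gonchar's lemma \cite{Gon75}. Let $m\to\infty$ through the indices of Lemma~\ref{poles}. Since $\rho_m(r_1)^{1/m}\to0$, estimates \e{eq:gf}, \e{eq:NP} and (b) show that the maximum of $|f-\pi_m|$ on the circle $|z|=r_m'$ tends to zero.

Let $A$ and $A_m$ be the monic polynomials whose zeros are the poles of $f$ and of $\pi_m$ in $|z|<2$. Then $\deg A_m\le N=\deg A$. By the maximum principle,
\[
A_m\cdot(Af)-A\cdot(A_m\pi_m)\to0\quad\text{uniformly for }|z|\le2-\theta .
\]
The function $Af$ does not vanish at the zeros of $A$. So every limit point of the sequence $A_m$ is divisible by $A$, whence $A_m\to A$. Using the maximum principle once more, we get $A_m\pi_m\to Af$ uniformly for $|z|\le2-\theta$. As $A$ and $Af$ have no common zeros, $\pi_m\to f$ in the spherical metric uniformly in this disc. This completes the proof of Theorem~\ref{crit}. \qed

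\subsection{Proof of Theorem~\ref{main}}

Let us check the assumptions of Theorem~\ref{crit} with $R_0=\infty$. Subtracting the principal parts of $f$ in an arbitrarily large disc and using Taylor polynomials, we see that $\rho_n(r)^{1/n}\to0$. Condition \e{eq:hyper} is invariant under dilations, so it remains to prove \e{eq:fast} for $r=1/2$. We follow Parfenov's idea \cite{Par} of estimating products of singular values.

Write $f=h_0+f_1$, where $h_0$ is the sum of the principal parts of $f$ at its poles in $|z|\le1$. By \e{eq:hyper}, there are $\beta\in(0,2)$ and arbitrarily large $R$ such that
\[
T(4R,f_1)\le X:=\exp(R^\beta).
\]
Let $q(z)=\prod(1-z/z_l)$, where $z_l$ are the poles of $f_1$ in $|z|\le2R$, and let $F=qf_1=\sum c_lz^l$. We have $\sum\log(4R/|z_l|)\le X$. Hence $\deg q\le2X$ and $\log|q|\le X$ for $|z|\le2R$. The standard bound of the maximum modulus by the characteristic \cite[Theorem~1.6]{Hay} gives $\log|F|\le6X$ for $|z|\le R$.

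Let $s_0\ge s_1\ge\cdots$ be the singular values of the Hankel operator $\Gamma=(c_{i+j+1})_{i,j\ge0}$ in $\ell^2(\mathbb Z_+)$. We have $\Gamma=\Lambda\Gamma_R\Lambda$, where $\Lambda=\operatorname{diag}(R^{-i})$ and the Hankel operator $\Gamma_R=(c_{i+j+1}R^{i+j})$ has norm at most $e^{6X}$. By Horn's inequality \cite[Chapter~II]{GK},
\begin{equation}
s_0s_1\cdots s_{m-1}\le e^{6Xm}R^{-m(m-1)},\qquad m\ge1 .
\label{eq:horn}
\end{equation}

Fix $\beta'\in(\beta,2)$, and put $m_1=\lceil X^2\rceil$, $m_2=\lceil X^3\rceil$. If $R$ is large, then
\begin{equation}
s_m\le R^{-\beta'm}\quad\text{for some }m\in[m_1,m_2).
\label{eq:sm}
\end{equation}
Otherwise we would have $s_0\cdots s_{m_2-1}\ge R^{-\beta'(m_1^2+m_2^2/2)}$, which contradicts \e{eq:horn} for $m=m_2$.

By the Adamyan--Arov--Krein theorem \cite{AAK}, there is a Hankel operator $\Gamma'=(c'_{i+j+1})$ of rank at most $m$ whose distance from $\Gamma$ in the operator norm equals $s_m$. By Kronecker's theorem, $h=c_0+\sum_{l\ge1}c_l'z^l$ is a rational function of degree at most $m$. The first column of $\Gamma-\Gamma'$ has norm at most $s_m$, and so $|F-h|\le2s_m$ for $|z|\le1/2$. In this disc $|q|\ge2^{-\deg q}$. Approximating $f$ by $h_0+h/q$, we obtain from \e{eq:sm} that
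\[
\rho_n(1/2)\le2^{2X+1}R^{-\beta'm},\qquad n=m+\deg q+\deg h_0 .
\]
As $R\to\infty$, we have $n\to\infty$, $m/n\to1$, $X/n\to0$ and $\log n\le4R^\beta$. Thus \e{eq:fast} holds for any $\sigma>0$ with $1+\sigma<\beta'/\beta$. \qed

\section{Discussion}

\subsection{Functions with essential singularities}

Theorem~\ref{crit} also applies in discs of finite radius. For example, let $f=\Phi\circ h$, where $\Phi$ is entire of finite order and $h$ is rational with $h(0)\ne\infty$. Composing the Taylor polynomials of $\Phi$ with $h$, we see that $\rho_n(r)^{1/n}=O(n^{-c})$ for some $c>0$, provided $h$ has no poles in $|z|\le r$. So the conclusion of the Baker--Gammel--Wills conjecture holds in the largest disc centered at $0$ that is free of poles of $h$.

\subsection{The exponent two}

Two facts combine to give the number $2$ in \e{eq:hyper}. First, a function meromorphic in a disc of radius $R$ admits, for suitable degrees $n$, rational approximation at nearly the rate $R^{-2n}$. So $e^{S}$ is close to $R^2$. Second, the error in \e{eq:add} is essentially the area of a lemniscate, which is close to $e^{-S}$. This allows nearly $e^S$ bisections. Since $n$ has to exceed $T(4R,f)$, we need $\log T(4R,f)$ to be somewhat smaller than $R^2$.

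We have not proved that the exponent $2$ is optimal, and we make no assertion about functions for which \e{eq:hyper} fails.

\end{document}
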